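\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\C}{\mathbf C}
\newcommand{\F}{\mathbf F}
\newcommand{\PP}{\mathbf P}
\newcommand{\DD}{\mathbf D}
\newcommand{\ms}{\mathscr}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\ol}{\overline}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\dR}{\mathrm{dR}}
\renewcommand{\H}{\operatorname{H}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\ch}{ch}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[subsection]
\newtheorem{prop}[lem]{Proposition}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
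\theoremstyle{remark}
\newtheorem{remark}[lem]{Remark}

\title{Finiteness of hyperk\"ahler varieties over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $k$ be a finite field of characteristic $p\ge5$. We prove that only finitely many hyperk\"ahler varieties over $k$ belong to a given deformation type with $b_2\ge5$. No polarization is fixed. By the recently established finiteness of deformation types, there are then only finitely many with $b_2\ge5$ in each dimension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A variety with trivial canonical bundle has no preferred polarization, and the varieties of one deformation type may fill out infinitely many moduli spaces. Over a finite field, their number is nonetheless known to be finite in two cases. For abelian varieties this is a theorem of Zarhin \cite{Za}. For K3 surfaces in characteristic at least $5$, Lieblich, Maulik and Snowden \cite{LMS} showed that finiteness is equivalent to the Tate conjecture, which is now a theorem \cite{NO,Mau,Ch1,MP1}. We prove finiteness for hyperk\"ahler varieties of every dimension.

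We call a smooth projective geometrically connected variety $X$ over a perfect field \emph{hyperk\"ahler} if the following hold.
\begin{enumerate}
\item[(H1)] We have $h^{1,0}=h^{0,1}=0$ and $h^{0,2}=1$, and $\H^0(X,\Omega^2)$ is spanned by a nowhere degenerate form.
\item[(H2)] We have $\sum_{i+j=r}h^{i,j}=b_r$ for all $r$.
\item[(H3)] The cup product $\H^1(X,T_X)\times\H^1(X,\Omega^1)\to\H^2(X,\ms O)$ is perfect.
\end{enumerate}
In characteristic zero, (H1) is equivalent to the usual definition \cite{Schw} and implies the other two conditions. In characteristic $p$, condition (H2) says that the Hodge spectral sequence degenerates and crystalline cohomology is torsion free. Condition (H3) plays the role of the requirement that $p$ not divide the discriminant of the Beauville--Bogomolov form; see Remark~\ref{R:perfect}. All K3 surfaces are hyperk\"ahler, as are all but finitely many reductions of a hyperk\"ahler variety over a number field.

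In characteristic $p\ge5$, the varieties we consider lift to characteristic zero (Proposition~\ref{P:form}). We say that $X$ belongs to a given deformation type of complex manifolds if one of its lifts does.

\begin{mainthm}
Let $k$ be a finite field of characteristic $p\ge5$.
\begin{enumerate}
\item Up to $k$-isomorphism, only finitely many hyperk\"ahler varieties over $k$ belong to a given deformation type with $b_2\ge5$.
\item Every hyperk\"ahler variety $X$ over $k$ with $b_2\ge5$ satisfies the Tate conjecture for divisors. More precisely, $\rk\Pic(X)$ is the multiplicity of $\#k$ as a root of the characteristic polynomial of Frobenius on $\H^2$.
\end{enumerate}
\end{mainthm}

All known hyperk\"ahler manifolds have $b_2\ge7$. By \cite{EFGMS} and the recent proofs of the SYZ conjecture \cite{EM,OA}, each dimension contains only finitely many deformation types with $b_2\ge5$; see \cite[Corollary 1.3]{EM}. These preprints are used only to draw the following conclusion.

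\begin{corollary}
Over a finite field of characteristic at least $5$ there are, in each dimension, only finitely many hyperk\"ahler varieties with $b_2\ge5$.
\end{corollary}

In particular, such a variety has finitely many twisted forms, and finitely many hyperk\"ahler birational models over $k$.

Part (1) is the principal result. Over number fields, the analogous statement with a fixed set of bad primes is due to Andr\'e \cite{An} in the polarized case and to Fu, Li, Takamatsu and Zou \cite{FLTZ} in general. Over finite fields, Charles \cite{Ch2} obtained birational boundedness results for certain moduli spaces of sheaves with a line bundle of bounded degree. Part (2) was known in many cases, under hypotheses on the polarization, the deformation type, the height or the size of $p$ \cite{Ch1,Y,HYZ,FHL}. We need it without them, and deduce it from Madapusi Pera's theorem on special endomorphisms by the lifting method of \cite{NO,Ch1,MP1}.

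As in \cite{LMS}, the Tate conjecture leaves finitely many possibilities for the Picard lattice. For a K3 surface one concludes with two further facts: the lattice determines the ample cone, and polarized surfaces of a given degree form a bounded family. We do without both. In place of ample bundles we use line bundles that are positive on all rational curves. To find one of bounded degree, we show that the rational curves which could obstruct it lift to characteristic zero, where Amerik and Verbitsky have bounded the walls of the ample cone. The lifting rests on a dimension estimate whose usual proof fails in characteristic $p$, and which we derive from the hard Lefschetz theorem. Next we show that positivity on rational curves suffices for the Matsusaka--Mumford theorem. Finally, the lifts of each variety sweep out a ball of definite radius in a Shimura variety, centered in a fixed compact set of $p$-adic points. If there were infinitely many varieties, two would share a lift, and these two would be isomorphic.

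\medskip\noindent{\bf Notation.}
The field $k$ has $p^f$ elements, with $p\ge5$, and $W=W(k)$ has Frobenius $\sigma$. The letter $X$ denotes a hyperk\"ahler variety over $k$ of dimension $2n$ with $b=b_2\ge5$. We put $m=b-2$ and $\ol X=X_{\ol k}$. We fix an isomorphism $\ol\Q_p\cong\C$, and use the same symbol for a line bundle and its first Chern class.

\section{Lifting to characteristic zero}

This section adapts the deformation theory of K3 surfaces in \cite{D2,Og,NO}; compare \cite{Y,FHL}. A \emph{lift} of $X$ is a smooth projective scheme over the integers of a finite extension of $W[1/p]$ whose special fiber is the base change of $X$.

\subsection{The Beauville--Bogomolov form}\label{S:form}

We have $\H^0(X,T_X)\cong\H^0(X,\Omega^1)=0$. A variety with trivial canonical bundle satisfying (H2) has unobstructed deformations in mixed characteristic \cite[Theorem A]{BT}. Hence $X$ has a universal formal deformation $\mf X$ over $R=W[\![t_1,\dots,t_m]\!]$.

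The de Rham cohomology of $\mf X/R$ carries a connection, so after inverting $p$ it is locally free, of ranks $b_r$. By (H2) and semicontinuity, the Hodge cohomology of $\mf X/R$ is free and commutes with base change, and the Hodge spectral sequence degenerates. Put $\mc H=\H^2_{\dR}(\mf X/R)$, with its Hodge filtration $F^\bullet$, connection $\nabla$, and Frobenius $\phi$ relative to $\sigma(t_i)=t_i^p$. Its fiber at $t=0$ is $M=\H^2_{\cris}(X/W)$. By Mazur's theorem \cite[\S8]{BO1}, we have $\phi(F^i)\subset p^i\mc H$, and the kernel of $\phi$ modulo $p$ is $F^1$. The Chern class map
\begin{equation}\label{E:inj}
\Pic(\ol X)/p\longrightarrow\H^2_{\dR}(\ol X)
\end{equation}
is injective \cite[Corollary 1.4]{Og}.

Let $e_0$ generate $F^2$ and put $e_i=\nabla_ie_0$. By (H1), the vectors $e_0,\dots,e_m$ are a basis of $F^1$. Complete them to a basis of $\mc H$ by a vector $e_\infty$. Then
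\[
\nabla_ie_j\equiv\beta_{ij}e_\infty\pmod{F^1},
\]
and (H3) says that $(\beta_{ij})$ is invertible. We use the same names for the resulting basis of $M$.

Following \cite[\S4]{H1}, we define in every cohomology theory
\[
q(x,y)=d_n\int\sqrt{\td}\cdot xy,\qquad q(x)=q(x,x),
\]
where $d_n$ is a fixed positive integer clearing the denominators of $\sqrt{\td}$ in codimension $2n-2$. Over $\C$ this is a positive multiple of the Beauville--Bogomolov form. On $\mc H$ it is horizontal, and satisfies $q(F^2,F^1)=0$ and $q(\phi x,\phi y)=p^2\sigma q(x,y)$.

We will use the standard compatibilities among the $p$-adic comparison isomorphisms, together with one integral statement. There is a functor $\DD$ taking a Galois stable lattice in a crystalline representation $V$ to a lattice in $D_{\cris}(V)$, compatible with tensor products, duals and exterior powers \cite[Theorem 1.2.1]{Ki}. For a smooth proper scheme over the integers of a $p$-adic field whose special fiber has torsion free crystalline cohomology, $\DD$ takes the $p$-adic cohomology of the generic fiber to the crystalline cohomology of the special fiber \cite[Theorem 14.6]{BMS}.

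\begin{prop}\label{P:form}
\leavevmode
\begin{enumerate}
\item The variety $X$ has a lift, and the generic fiber $Y$ of any lift is hyperk\"ahler.
\item On $\mc H$ we have $q=p^aq_0$ with $a\ge0$ and $q_0$ perfect. In particular $F^1=(F^2)^\perp$.
\item The group $\Pic(\ol X)$ is free of finite rank. On it, $q$ is nondegenerate with one positive eigenvalue, and is positive on ample classes.
\item The absolute value $\Delta(X)$ of the discriminant of $(\H^2(Y_\C,\Z),q)$ depends only on $X$. Its $p$-adic valuation is $ab$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Since $h^{0,1}=0$, the group $\Pic(\ol X)$ is finitely generated. After enlarging $k$, choose an ample class $h$ not divisible by $p$. As $h^{0,2}=1$, the locus over which $h$ extends is defined by one equation $g_h\in R$. Suppose that $p$ divides $g_h$. Then $h$ gives a horizontal element $\sum_{j=0}^m c_je_j$ of $F^1/p$. Applying $\nabla_i$ gives $\sum_{j\ge1}\beta_{ij}c_j=0$, so $c_j=0$ for $j\ge1$, and then $c_0=0$. This contradicts the injectivity of \eqref{E:inj}. Thus $R/(g_h)$ is flat over $W$. It therefore has a point in the integers of a finite extension, and Grothendieck's existence theorem yields a lift. By freeness of Hodge cohomology, the generic fiber of any lift satisfies (H1).

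(2) The form $q$ is nondegenerate at the point given by a lift. Write $q=p^aq_0$ with $q_0\not\equiv0$ modulo $p$, and put $u=q_0(e_0,e_\infty)$. Differentiating $q_0(e_0,e_j)=0$ gives
\begin{equation}\label{E:beta}
q_0(e_i,e_j)=-u\beta_{ij}\qquad(1\le i,j\le m).
\end{equation}
So the discriminant of $q_0$ is $u^b$ times a unit. The ideal it generates is nonzero and stable under differentiation, hence becomes the unit ideal in $R[1/p]$. Thus $u$ is a unit times a power of $p$.

Suppose that $p\mid u$, and compute modulo $p$. Then $q_0$ vanishes on $F^1$. For each $i$ choose $l$ such that $\beta_{li}$ is a unit. Applying $\nabla_l$ to $q_0(e_i,e_i)=0$ gives $q_0(e_i,e_\infty)=0$, and applying it again gives $q_0(e_\infty,e_\infty)=0$. So $q_0\equiv0$, a contradiction.

(3) By specialization from $Y$, the variety $\ol X$ is simply connected. It also has no nonzero global $1$-forms, so $\Pic(\ol X)$ is torsion free. The Fujiki relation $x^{2n}=c\,q(x)^n$, with $c>0$, holds on $\H^2(\ol X,\Q_\ell)$ because it holds for $Y$. Hence $q$ has no zero on the ample cone. It is positive there, since it is positive on a polarization of $Y$. The signature now follows from the Fujiki relation and the Hodge index theorem.

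(4) At $\ell\ne p$ use smooth and proper base change. At $p$ apply $\DD$ to the determinant of $q$.
\end{proof}

\begin{remark}\label{R:perfect}
Suppose that $X$ satisfies (H1) and (H2) and has a lift whose primitive Beauville--Bogomolov form has discriminant prime to $p$. Applying $\DD$, we find that a multiple of $q$ is perfect on $M$. Then \eqref{E:beta}, whose derivation does not use (H3), shows that (H3) holds.
\end{remark}

\subsection{The period disk}

Let $\Lambda$ be a $p$-adically complete noetherian flat $W[\sqrt p]$-algebra. A \emph{period} of $X$ over $\Lambda$ is a line $\Lambda\omega\subset M\otimes\Lambda$ with $q(\omega)=0$ and $\omega\equiv e_0$ modulo $\sqrt p$. For $t\in(\sqrt p\Lambda)^m$, let $\mf X_t$ be the induced formal scheme over $\Lambda$. Since $p\ge5$, the ideal $\sqrt p\Lambda$ has topologically nilpotent divided powers. This gives a horizontal identification $\H^2_{\dR}(\mf X_t/\Lambda)=M\otimes\Lambda$.

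\begin{prop}\label{P:disk}
The map $t\mapsto F^2\H^2_{\dR}(\mf X_t/\Lambda)$ is a bijection from $(\sqrt p\Lambda)^m$ to the set of periods over $\Lambda$. A line bundle on $X$ extends to $\mf X_t$ if and only if it is orthogonal to the period of $\mf X_t$.
\end{prop}

\begin{proof}
The line $F^2$ is spanned by $\sum_\alpha(\nabla^\alpha e_0)(0)\,t^\alpha/\alpha!$. Scale this vector so that its $e_0$-coordinate is $1$. Its coordinates along $e_1,\dots,e_m$ are then
\[
t+\sum_{|\alpha|\ge2}c_\alpha t^\alpha/\alpha!,\qquad c_\alpha\in W^m.
\]
Substitute $t=\sqrt p\,v$ and divide by $\sqrt p$. The coefficient of $v^\alpha$ has valuation at least $(|\alpha|-1)(\frac12-\frac1{p-1})$, so we obtain a bijection of $\Lambda^m$. The $e_\infty$-coordinate of a period is uniquely determined by the others, by Hensel's lemma. This proves the first assertion.

The obstruction to extending a line bundle across a nilpotent divided power ideal is the image of its crystalline Chern class in $\H^2(\ms O)$; see \cite[\S2]{D2} or \cite[\S3]{BO2}. Here we use that Hodge cohomology is free and commutes with base change. Extensions are unique as $h^{0,1}=0$, so we may pass to the limit. The second assertion follows, since $F^1=(F^2)^\perp$.
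\end{proof}

\subsection{Lifting two classes at once}

Put $T=M^{\phi=p}$. An element $\xi\in T$ lies in $F^1$ modulo $p$, and we write $\bar\xi$ for its image in $\H^1(X,\Omega^1)$. Call $X$ \emph{supersingular} if all slopes of $M$ equal $1$. Let $k'$ be the quadratic extension of $k$.

\begin{prop}\label{P:two}
Assume that $\rk T=b$ if $X$ is supersingular. Let $\xi\in T\smallsetminus pT$.
\begin{enumerate}
\item The image of $T$ spans a subspace of $\H^1(X,\Omega^1)$ of dimension at least $\min(2,\rk T)$.
\item If $\bar\xi\ne0$, then some period over $W(k')[\sqrt p]$ is orthogonal to $\xi$.
\item If $\xi'\in T$ and $\bar\xi'\notin k\bar\xi$, then some period over $W(k')[\sqrt p]$ is orthogonal to both $\xi$ and $\xi'$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Suppose that $X$ is not supersingular. The Newton--Hodge decomposition \cite[Theorem 1.6.1]{Ka} gives $M=M_{<1}\oplus M_1\oplus M_{>1}$, with $\phi/p$ bijective on $M_1$. Thus $T\otimes k$ injects into $M_1/p\subset F^1/p$. The form $q_0$ is perfect on $M_1$, whereas $F^2$ is the radical of $F^1$. So $M_1/p$ injects into $\H^1(X,\Omega^1)$.

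If $X$ is supersingular, then $p$ kills the discriminant group of $(T,q_0)$ by \cite[3.13]{Og}. Hence $M/(T\otimes W)$ has length at most $b/2$. The span of $T$ in $F^1/p$ thus has dimension at least $3$, and its span modulo $F^2$ has dimension at least $2$.

(2) and (3). We look for a period spanned by
\[
\omega=e_0+\sqrt p\,v+pw\,e_\infty,\qquad v\in\langle e_1,\dots,e_m\rangle.
\]
Modulo $\sqrt p$, the equation $q_0(\omega)/p=0$ reads $q_0(\bar v)+2u\bar w=0$. For $\eta\in T$, the equation $q_0(\omega,\eta)/\sqrt p=0$ reads $q_0(\bar v,\bar\eta)=0$. If $\bar\xi\ne0$, then $(\bar v,\bar w)=(0,0)$ is a smooth solution of the relevant system, and Hensel's lemma applies.

It remains to treat (3) when $\bar\xi=0$. Then $\xi=ce_0+px$ with $c$ a unit. We have $x\notin F^1+pM$, since otherwise $p\xi=\phi\xi$ would lie in $p^2M$. So $q_0(e_0,x)$ is a unit. The equation $q_0(\omega,\xi)/p=0$ reduces to $cu\bar w+q_0(e_0,x)=0$, which prescribes a nonzero value of $\bar w$. We must therefore find $\bar v\in(\bar\xi')^\perp$ with a prescribed nonzero value of $q_0(\bar v)$. As $m\ge3$, this hyperplane is not totally isotropic, so there is a solution over $k'$. It is smooth because $q_0(\bar v)\ne0$, and Hensel's lemma applies again.
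\end{proof}

\section{The Tate conjecture}

\subsection{Kuga--Satake charts}

Let $\ms M$ be the moduli stack over $\ol\Q_p$ of polarized hyperk\"ahler varieties with $b_2\ge5$. It is a smooth Deligne--Mumford stack, and the part where the dimension and degree are bounded is of finite type \cite{KM}.

A lattice $V$ of signature $(*,2)$ that is self-dual at $p$ defines a GSpin Shimura variety. At sufficiently small level away from $p$, it has a smooth integral model $\ms S$, finite over a Siegel moduli scheme \cite{Ki,MP2}. There is an abelian scheme $A\to\ms S$, and in each realization there is a subobject $\mathbf V\subset\End\H^1(A)$. An endomorphism of $A$ is \emph{special} if its realizations lie in $\mathbf V$.

\begin{prop}\label{P:KS}
Each connected component $\ms M^0$ of $\ms M$ is covered by finitely many \'etale maps $U\to\ms M^0$ from connected varieties, each carrying the following data over some finite extension $K$ of $\Q_p$.
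\begin{enumerate}
\item An \'etale map $\rho\colon U\to Z$ to a smooth variety, and a finite map $Z\to\ms S_K$.
\item An orthogonal decomposition $\mathbf V|_Z=\mathbf E\oplus\mathbf E'$, where $\mathbf E'$ is spanned by special endomorphisms of $A|_Z$. The local period maps of $\mathbf E_{\dR}$, with values in the quadric of isotropic lines, are \'etale.
\item An isometry of rational variations of Hodge structure between $\rho^*\mathbf E$ and the primitive part of $\H^2(1)$ of the universal family, with the form $-q$. Its $\ell$-adic realizations are defined over $K$. The $p$-adic one induces, by de Rham comparison, an isomorphism of filtered bundles with connection.
\item A variety $Z'$ with a map $Z\to Z'$ and a quasi-finite map $\ms M^0\to Z'$, which agree on $U$.
\end{enumerate}
If the fiber at a point $u$ of $U$ over a finite extension $K'$ of $K$ has good reduction, then the image of $\rho(u)$ lies in $\ms S(\ms O_{K'})$.
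\end{prop}

\begin{proof}
This is the construction of \cite{D1,An}. Embed the primitive lattice $P$, with the form $-q$, into a lattice $V$ as above. Let $Z$ be a component of the GSpin Shimura variety of $P$ at small level, and let $Z'$ be the quotient of the period domain by $\mathrm O(P)$. On a finite \'etale cover $U$ of any connected chart, the period map lifts to $Z$. It is algebraic by Borel's theorem and \'etale by the local Torelli theorem. All these varieties and maps descend to some $K$.

Since $\rho$ is dominant, geometric monodromy acts absolutely irreducibly on $\rho^*\mathbf E_\ell$. The $\ell$-adic isometry is therefore Galois equivariant up to a sign. Replacing $K$ by the compositum of its finitely many quadratic extensions removes the sign for all $\ell$. The de Rham isomorphism is obtained by applying the functor $D_{\dR}$ of \cite{LZ}. This functor computes relative de Rham cohomology \cite{Scho}, and takes $\mathbf E_p$ to $\mathbf E_{\dR}$ by \cite{Bl}.

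In the case of good reduction, inertia acts trivially on $\mathbf V_\ell$ for $\ell\ne p$. It thus acts on $\H^1(A_{\rho(u)})$ by scalars. The polarization forces these to be $\pm1$, and the level structure forces them to be $1$. So $A_{\rho(u)}$ has good reduction, and the point extends because $\ms S$ is finite over the Siegel scheme.
\end{proof}

We will use the following consequence twice. Let $D$ be a closed polydisk over $K$ with a map to $Z^{\mathrm{an}}$, whose center goes to a point of $\ms S(\ms O_K)$ with reduction $x$. After shrinking $D$, the map to $\ms S$ is defined over the ring $\ms O(D)^\circ$ of power-bounded functions and is constant modulo $p$. Hence $\H^1_{\dR}(A)|_D=\H^1_{\cris}(A_x)\otimes\ms O(D)$ horizontally, and
\begin{equation}\label{E:triv}
\mathbf E_{\dR}|_D=E\otimes_K\ms O(D)\quad\text{for a subspace }E\subset\End\H^1_{\cris}(A_x)\otimes K.
\end{equation}

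\subsection{Proof of Main Theorem (2)}

We use \cite[Theorem 6.4]{MP1} in the following form. Let $x\in\ms S(\ol\F_p)$, and suppose that the spaces of Tate classes in the crystalline and all the $\ell$-adic realizations of $\mathbf V_x$ have the same dimension. Then the special endomorphisms of $A_x$ span the crystalline Tate classes over $\Q_p$.

Let $r$ be the number of eigenvalues of Frobenius on $\H^2(\ol X,\Q_\ell(1))$ that are roots of unity, counted with multiplicity. By \cite{KaMe}, it is independent of $\ell$ and can be computed from $M$. It is enough to show that $\rk\Pic(\ol X)=r$, so we may enlarge $k$ freely.

Apply Proposition~\ref{P:KS} to any lift. It embeds the primitive $\ell$-adic and crystalline cohomology of $X$ into $\End\H^1$ of an abelian variety over a finite field. Hence the linear Frobenius acts semisimply on $\H^2$. After enlarging $k$ we thus have $\rk T=r$. If $X$ is supersingular, then $r=b$ by Kronecker's theorem. So Proposition~\ref{P:two} applies.

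We may assume $r\ge2$. Let $h$ be ample and not divisible by $p$; then $h\notin pT$ by \eqref{E:inj}. Proposition~\ref{P:two} gives a period $\omega_0$ orthogonal to $h$ and to a second, independent element of $T$. Projecting that element to $h^\perp$, we obtain a nonzero $\xi\in T[1/p]\cap h^\perp$ with $q(\xi,\omega_0)=0$.

Let $D$ be a small closed polydisk centered at $\omega_0$ in the smooth quadric of isotropic lines in $h^\perp$. Proposition~\ref{P:disk}, with $\Lambda=\ms O(D)^\circ$, gives a family of lifts of $(X,h)$ parametrized by $D$. After enlarging the ground field and shrinking $D$, this family comes from a map to a chart $U$, and \eqref{E:triv} holds. The horizontal isomorphism in Proposition~\ref{P:KS}(3) is then a constant isomorphism
\[
\theta\colon h^\perp\otimes K\longrightarrow E.
\]
At the center of $D$ it is obtained by applying $D_{\cris}$ to an isomorphism of Galois representations. It therefore identifies the crystalline Tate classes on the two sides.

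In every realization, the Tate classes of $\mathbf V_x$ have dimension $r-1+\rk\mathbf E'$. So Madapusi Pera's theorem applies. Let $\mathsf L$ be the $\Q$-vector space of special quasi-endomorphisms of $A_x$ orthogonal to $\mathbf E'$. The pairing on special endomorphisms is rational, so $\mathsf L$ is dense in $\theta(T[1/p]\cap h^\perp)$.

The function $q(\xi,\omega)$ on $D$ vanishes at the center but not identically. Any function sufficiently close to it is a nonunit of $\ms O(D)$. Thus, for every $\alpha\in\mathsf L$ close to $\theta(\xi)$, there is a point $z\in D(\ol K)$ whose period is orthogonal to $\theta^{-1}(\alpha)$. This means that $\alpha$ lies in $F^0\mathbf E_{\dR,z}$, and so preserves the Hodge filtration of $A_z$. By \cite[Theorem 3.15]{BO2}, a multiple of $\alpha$ lifts to an endomorphism of $A_z$.

The Betti realization of this endomorphism is a Hodge class in $\mathbf E_z$. By the Lefschetz theorem it corresponds to a rational divisor class on the lift of $X$ at $z$. The two classes correspond in $p$-adic cohomology, hence also in de Rham cohomology. Specializing the divisor shows that $\theta^{-1}(\alpha)\in\Pic(\ol X)\otimes\Q$. The classes so obtained span $T[1/p]\cap h^\perp$. Therefore $\rk\Pic(\ol X)=r$. \qed

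\medskip
In view of \eqref{E:inj}, we now know that $T=\Pic(X)\otimes\Z_p$ over any finite ground field. In particular, Proposition~\ref{P:two} applies whenever $\Pic(X)=\Pic(\ol X)$.

\section{Rational curves}

\subsection{Dimension bounds for unsplit families}

A \emph{rational curve} on $\ol X$ is an integral curve with normalization $\PP^1$. We call it \emph{unsplit} if it is not numerically equivalent to a sum of two or more rational curves, repetitions allowed.

\begin{prop}\label{P:unsplit}
If $\nu\colon\PP^1\to\ol X$ is the normalization of an unsplit rational curve $C$, then $\Hom(\PP^1,\ol X)$ has dimension at most $2n+1$ at $[\nu]$.
\end{prop}

Over $\C$ this is proved by restricting the symplectic form to the locus swept out by the curves; see \cite[\S4]{AV1}. That argument requires generic smoothness. Indeed, rational curves on a K3 surface can move in characteristic $p$, as on the unirational surfaces of \cite{Zou}. The proof below was suggested by the relation between the hard Lefschetz property and semismall maps \cite{dCM}.

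\begin{proof}
Let $S$ be an irreducible component, containing $C$, of the normalized space of rational curves. Let $\mc U\to S$ be the universal $\PP^1$-bundle \cite[II.2.11--2.15]{Ko}. We must show that $\dim S\le2n-2$. Since $C$ is unsplit, $S$ is proper. By bend and break \cite[II.5]{Ko}, only finitely many of its members pass through two given distinct points. So the image $\Gamma$ of
\[
\mc U\times_S\mc U\longrightarrow\ol X\times\ol X
\]
has dimension $\dim S+2$.

Choose $\lambda\in\H^2(\ol X,\Q_\ell)$ with $\lambda\cdot C=0$ and $q(\lambda)\ne0$. This is possible because a hyperplane is not totally isotropic. The pullback of $\lambda$ to $\mc U$ vanishes on the fibers, so it comes from $S$. Hence $\lambda'=\lambda\otimes1-1\otimes\lambda$ pulls back to zero on $\mc U\times_S\mc U$. By the projection formula, $\lambda'\cup[\Gamma]=0$.

On a complex hyperk\"ahler manifold, every class with nonzero Beauville--Bogomolov square has the hard Lefschetz property. Indeed, the spin group of $\H^2$ acts on the complex cohomology by ring automorphisms \cite[\S4]{LL}, and is transitive on nonisotropic lines. Since $X$ lifts, $\lambda$ and $-\lambda$ have this property on $\ol X$. Therefore $\lambda'$ has it on $\ol X\times\ol X$, and multiplication by $\lambda'$ is injective in degrees below $4n$. The class $[\Gamma]$ is nonzero and has degree $8n-2\dim\Gamma$. We conclude that $\dim\Gamma\le2n$.
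\end{proof}

\subsection{Lifting rational curves}

Rigid rational curves on K3 surfaces were lifted by a dimension count in \cite{BHT}. Proposition~\ref{P:unsplit} allows us to argue similarly.

\begin{prop}\label{P:curve}
Let $C$ be an unsplit rational curve on $\ol X$. At least one of the following holds.
\begin{enumerate}
\item The normalization of $C$ extends to a map from $\PP^1$ to some lift of $X$.
\item There are an ample class $h$ and a number $c>0$ such that $L\cdot C=c\,q(L,h)$ for all $L\in\Pic(\ol X)$.
\end{enumerate}
\end{prop}

Enlarge $k$ so that $\Pic(X)=\Pic(\ol X)$ and the normalization $\nu$ of $C$ is defined over $k$. By Proposition~\ref{P:two}(1) there is a line bundle $h$ with $\bar h\ne0$. Adding $p$ times a sufficiently ample class, we may take $h$ ample. By (H3), the equation $g_h$ has a nonzero linear term modulo $p$. So $R_h=R/(g_h)$ is a power series ring in $m-1$ variables over $W$, and it carries a projective deformation $\mc X$ of $X$. Choose a lift $\sigma$ of Frobenius to $R_h$, and put $\mc H_h=\mc H\otimes R_h$.

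\begin{lem}\label{L:generic}
If $\eta\in\mc H_h$ is horizontal and $\phi\eta=p\eta$, then $\eta\in\Z_ph$.
\end{lem}

\begin{proof}
Let $\nabla_i$ now denote differentiation along the coordinates of $R_h$. Modulo $p$, both $\eta$ and $h$ lie in $F^1=e_0^\perp$. Differentiating twice, we see that modulo $p$ both are orthogonal to all the vectors $e_0$, $\nabla_ie_0$ and $\nabla_i\nabla_je_0$.

At the closed point, the $\nabla_ie_0$ span a hyperplane in $\H^1(X,\Omega^1)$. It is not totally isotropic, as $m\ge3$. Hence
\[
q_0(e_0,\nabla_i\nabla_je_0)=-q_0(\nabla_ie_0,\nabla_je_0)
\]
is a unit for some $i,j$. The span of our vectors therefore contains a direct summand of rank $b-1$. It follows that $\eta=ch+px$ with $c\in R_h$ and $x\in\mc H_h$.

The equation $\phi\eta=p\eta$ becomes $(c-\sigma c)h=\phi x-px$. Choose $y\in F^1$ with $q_0(h,y)$ a unit, and pair this equation with $\phi(y)/p$. We obtain
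\[
(c-\sigma c)\,\sigma(q_0(h,y))\equiv0\pmod p.
\]
So the reduction of $c$ lies in $\F_p$, and we may take $c\in\Z_p$. Then $x$ satisfies the hypotheses of the lemma, and we conclude by iteration.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:curve}]
Let $S$ be the complete local ring of $\Hom_{R_h}(\PP^1,\mc X)$ at $[\nu]$. Since $\chi(\nu^*T_X)=2n$, we have $\dim S\ge2n+m$ by \cite[II.1.7]{Ko}. If $p$ is not nilpotent in $S$, then $S$ has a point in the integers of a $p$-adic field, and (1) holds.

Suppose that $p$ is nilpotent. By Proposition~\ref{P:unsplit}, the closed fiber of $S$ over $R_h$ has dimension at most $2n+1$. The quotient of $S$ by $2n+1$ suitable elements is thus finite over $R_h$, and has dimension at least $m-1$. So $S$ has a quotient domain $S'$ that is finite over $R_0=R_h/p$, of some rank $r>0$.

Let $G$ be the direct image of the structure sheaf under the proper map $\PP^1_{S'}\to\mc X_{R_0}$. It has a finite locally free resolution, since $\mc X_{R_0}$ is regular and projective over $R_0$. Its derived restriction to $X$ has class
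\[
\sum_j(-1)^j\dim_k\operatorname{Tor}_j^{R_0}(S',k)\cdot[\nu_*\ms O]=r[\nu_*\ms O]
\]
in $K_0(X)$. The crystalline class $\ch_{2n-1}(G)\in\H^{4n-2}_{\dR}(\mc X/R_h)[1/p]$ is horizontal, and $\phi$ multiplies it by $p^{2n-1}$. Define $\eta\in\mc H_h[1/p]$ by
\[
q(\eta,x)=\int\ch_{2n-1}(G)\,x.
\]
Then $\eta$ is horizontal and $\phi\eta=p\eta$. By Lemma~\ref{L:generic}, it is a $\Q_p$-multiple of $h$. At the closed point we have $q(\eta,L)=r\,L\cdot C$ for every $L\in\Pic(X)$. This gives (2); taking $L=h$ shows that the constant is a positive rational number.
\end{proof}

\subsection{Uniqueness of models}

For ample line bundles, the next statement is a case of the theorem of Matsusaka and Mumford \cite{MM}.

\begin{prop}\label{P:MM}
Let $Y$ be a smooth projective geometrically connected variety with trivial canonical bundle over a $p$-adic field $K$. Let $\mf Y$ and $\mf Y'$ be smooth proper formal models of $Y^{\mathrm{an}}$ over $\ms O_K$, with line bundles $L$ and $L'$ whose restrictions to $Y$ are isomorphic. Suppose that each has positive degree on every rational curve in its geometric special fiber. Then the two geometric special fibers, with their line bundles, are isomorphic.
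\end{prop}

\begin{proof}
Replace $K$ by the completion of its maximal unramified extension. By Raynaud's theory, $\mf Y$ is dominated by the completion of a projective model of $Y$. Artin's theorem on the existence of contractions \cite[Theorem 3.1]{Ar} shows that $\mf Y$ is the completion of a smooth proper algebraic space $\mc Y$ with generic fiber $Y$. The bundle $L$ algebraizes as well. Define $\mc Y'$ likewise, and let $g\colon\mc Y\dashrightarrow\mc Y'$ be the birational map.

The relative canonical bundles are trivial. Let $\mu$ and $\mu'$ be generators, and write $\mu'=c\mu$ with $c\in K^\times$. By symmetry we may assume $|c|\ge1$. The map $g$ is defined at the generic point of the special fiber, where its Jacobian is $c$. So $c$ is a unit and $g$ is \'etale there. Being birational, $g$ is an isomorphism in codimension one.

Let $\Gamma$ be the normalization of the graph of $g$, with projections $\pi$ and $\pi'$. Rescale the isomorphism $L|_Y\cong L'|_Y$ so that it extends in codimension one. Then $\pi'^*L'=\pi^*L(E)$ for a Cartier divisor $E$ that is exceptional for both projections. Choose a proper closed subset $B$ of the special fiber of $\mc Y$ outside which $\pi$ is an isomorphism and $E$ is zero.

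Fix a closed point $x$ of the special fiber of $\mc Y$. On an \'etale neighborhood of $x$, choose coordinates $z_1,\dots,z_d$ relative to $\ms O_K$ such that the curve $\Sigma_0=\{z_2=\dots=z_d=0\}$ in the special fiber passes through $x$ and meets $B$ nowhere else. Let $w\in\pi^{-1}(x)$ be a closed point. As $\Gamma$ is flat, there is a point $\gamma\in\Gamma(\ms O_{K'})$ through $w$ for some finite extension $K'$. The equations $z_i=z_i(\pi\gamma)$ for $i\ge2$ define a smooth curve $\Sigma$ over $\ms O_{K'}$, which contains $\pi\gamma$ and has special fiber $\Sigma_0$.

The map $\Sigma\smallsetminus\{x\}\to\Gamma$ extends to a surface $\widetilde\Sigma$ obtained by blowing up points over $x$. The fiber $F$ of $\widetilde\Sigma$ over $x$ is a point or a connected union of rational curves, and its image in $\Gamma$ contains $w$. The pullback of $E$ to $\widetilde\Sigma$ is supported on $F$. On each curve $C\subset F$ it has degree
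\[
E\cdot C=\pi'^*L'\cdot C\ge0.
\]
The intersection form on $F$ is negative definite, so the pullback of $-E$ is effective.

Suppose that a component of $E$ has positive coefficient. Take $w$ on this component and on no other. Near $w$ the divisor $E$ is effective and passes through $w$, so its pullback has a positive coefficient. This is a contradiction. Hence $E\le0$, and by symmetry $E=0$.

Now $\pi'^*L'$ has degree zero on each curve in $F$, so $\pi'$ contracts $F$. Consequently $\pi'(w)$ is the limit of $g$ along $\Sigma_0$, and does not depend on $w\in\pi^{-1}(x)$. Thus $\pi$ is finite and birational, hence an isomorphism. The same holds for $\pi'$.
\end{proof}

\section{Finiteness}

Fix $n$, $b\ge5$ and $\Delta$. Let $\ms F$ be the class of hyperk\"ahler varieties $X$ over $k$ with dimension $2n$, second Betti number $b$ and $\Delta(X)=\Delta$. We will show that $\ms F$ contains finitely many isomorphism classes.

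There are finitely many lattices of rank $b$ and discriminant $\pm\Delta$. Each is isomorphic to $(\H^2,q)$ for only finitely many deformation types of dimension $2n$ \cite[Theorem 4.3]{H1}. So all the lifts of all members of $\ms F$ belong to finitely many deformation types.

\subsection{Bounding the Picard lattice}

The argument here is that of \cite[\S\S2.1--2.2]{LMS}.

\begin{prop}\label{P:disc}
The lattices $(\Pic(X),q)$, for $X\in\ms F$, fall into finitely many isomorphism classes.
\end{prop}

\begin{proof}
It suffices to bound their discriminants. By the Weil conjectures, there are finitely many possibilities for the characteristic polynomial of the Frobenius $\Phi$ on $\H^2$. Write it as $(t-p^f)^rg(t)$ with $g(p^f)\ne0$. By Main Theorem (2), $r=\rk\Pic(X)$ and $(\Phi-p^f)g(\Phi)=0$.

Let $\ell\ne p$. The Kummer sequence shows that $N=\Pic(X)\otimes\Z_\ell$ is saturated in $\H^2(\ol X,\Z_\ell)$. The orthogonal projector onto $N\otimes\Q_\ell$ is $g(\Phi)/g(p^f)$. So $N\oplus N^\perp$ contains $g(p^f)\H^2(\ol X,\Z_\ell)$, and the discriminant of $N$ divides $g(p^f)^{2b}\Delta$.

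At $p$, regard $M$ as a $\Z_p$-lattice with the perfect form $\tr_{W/\Z_p}q_0$. Put $G(t)=g(t^f)(t^f-p^f)/(t-p)$. Then $(\phi-p)G(\phi)=0$, and $(\phi-p)M$ is orthogonal to $T=\Pic(X)\otimes\Z_p$. So the orthogonal projector onto $T[1/p]$ is $G(\phi)/G(p)$. As before, the discriminant of $(T,fq_0)$ divides $G(p)^{2bf}$. Finally $q=p^aq_0$, where $a$ is determined by $b$ and $\Delta$.
\end{proof}

\subsection{Constructing positive line bundles of low degree}

The \emph{positive cone} is the component of $\{q>0\}$ in $\Pic(\ol X)\otimes\mathbf R$ containing the ample classes.

\begin{defn}
A line bundle on $X$ is \emph{rationally positive} if it lies in the positive cone and has positive degree on every rational curve of $\ol X$.
\end{defn}

\begin{prop}\label{P:low}
There is a constant $d$ such that every $X\in\ms F$ carries a rationally positive line bundle $L$, defined over $k$, with $q(L)\le d$.
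\end{prop}

We recall two results on a complex hyperk\"ahler manifold $Y$ with $b_2\ge5$. First, a $(1,1)$-class in the positive cone is K\"ahler if and only if it is positive on all rational curves \cite{H2,Bou}. Second, inside the positive cone, the K\"ahler cone is bounded by a locally finite set of walls $z^\perp$, where $z\in\Pic(Y)$ and
\begin{equation}\label{E:walls}
-B\le q(z)<0
\end{equation}
for a constant $B$ depending only on the deformation type \cite{AV1,AV2}. Choose the sign of each such $z$ to be positive on K\"ahler classes. Applying the first result at a very general point of the wall, we see that $q(z,-)$ is a positive multiple of the class of a curve. We fix one constant $B$ that serves for all lifts of members of $\ms F$.

\begin{lem}\label{L:criterion}
Let $X\in\ms F$, let $H$ be ample, and let $L$ lie in the positive cone. Suppose that $q(z,L)>0$ for every $z\in\Pic(\ol X)$ satisfying \eqref{E:walls} and $q(z,H)>0$. Then $L$ is rationally positive.
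\end{lem}

\begin{proof}
Otherwise, among the rational curves $C$ with $L\cdot C\le0$, choose one of least $H$-degree. It is unsplit. Alternative (2) of Proposition~\ref{P:curve} would give $L\cdot C>0$. So $C$ is the specialization of a curve on the geometric generic fiber $Y$ of a lift.

Regard $\Pic(Y)$ as a sublattice of $\Pic(\ol X)$. By the Lefschetz theorem, the class of any curve on $Y$ is $q(y,-)$ for some $y\in\Pic(Y)\otimes\Q$. Specialization preserves $\ell$-adic cycle classes. Hence the degree of any $L'\in\Pic(\ol X)$ on the specialized curve is $q(y,L')$, whether or not $L'$ lifts.

Let $L_Y$ be the orthogonal projection of $L$ to $\Pic(Y)\otimes\Q$. It lies in the positive cone, because $\Pic(Y)$ contains an ample class and has negative definite complement. Let $z$ define a wall of the K\"ahler cone of $Y_\C$. It is a positive multiple of a curve class, so $q(z,H)>0$ by the previous paragraph. Thus $q(z,L_Y)=q(z,L)>0$. It follows that $L_Y$ is ample. If $y$ is the class of the lift of $C$, then
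\[
L\cdot C=q(y,L)=q(y,L_Y)>0,
\]
contrary to the choice of $C$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:low}]
The order of the Galois action of Frobenius on $\Pic(\ol X)$ divides an integer $\kappa$ depending only on $b$. Its invariants form the lattice $N=\Pic(X)$. Divide the positive cone of $N$ into chambers by the locally finite set of hyperplanes $y^\perp$, where $y\in N$ and $-\kappa^2B\le q(y)<0$.

There are finitely many chambers modulo $\mathrm O(N)$. Indeed, the translates of one rational polyhedral cone cover the positive cone \cite[Chapter II]{AMRT}, and only finitely many of our hyperplanes meet this cone inside the positive cone \cite[Proposition 3.4]{MY}. By Proposition~\ref{P:disc} there is thus a constant $d$, independent of $X$, such that every chamber contains an element $L\in N$ with $q(L)\le d$.

Choose such an $L$ in a chamber containing an ample class $H\in N$. Let $z$ be as in Lemma~\ref{L:criterion}, and let $y\in N$ be the sum of its first $\kappa$ Frobenius translates. Then $y/\kappa$ is the orthogonal projection of $z$ to $N\otimes\Q$. So $q(y)\ge-\kappa^2B$ and $q(y,H)>0$. If $q(y)<0$, then $q(y,L)>0$ because $L$ and $H$ share a chamber. If $q(y)\ge0$, the same inequality follows from the signature. In both cases $q(z,L)>0$, and the lemma applies.
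\end{proof}

\subsection{Finiteness of pairs}

\begin{prop}\label{P:pairs}
Fix $d$. The pairs $(X,L)$, with $X\in\ms F$ and $L$ a rationally positive line bundle satisfying $q(L)\le d$, fall into finitely many isomorphism classes over $\ol k$.
\end{prop}

We will meet formal lifts that are not known to be projective. The following lemma deals with their generic fibers.

\begin{lem}\label{L:open}
Let $\mc Y\to D$ be a smooth proper family of rigid spaces over a closed polydisk, with a line bundle $L$ that is ample on the fiber over $y\in D(K)$. There is a connected open subspace $D^\circ\subset D$ containing $y$, with $D^\circ(\ol K)$ open and dense in $D(\ol K)$, over which a power of $L$ embeds $\mc Y$ in a projective space.
\end{lem}

\begin{proof}
Choose a power of $L$ that is very ample and has no higher cohomology on $\mc Y_y$. By cohomology and base change, a basis of its sections extends to $\mc Y$. Remove from $D$ the image of the common zero locus of these sections. They now define a map to a projective space $\PP$ over the base. Remove the image of its ramification locus. The diagonal is then open and closed in $\mc Y\times_\PP\mc Y$; remove the image of its complement. Over what remains, the map is a closed immersion.

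At each step, by the proper mapping theorem, we removed a closed analytic subset not containing $y$. The complement of a proper closed analytic subset in a connected smooth rigid space is connected and dense \cite[\S2.2]{Co1}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:pairs}]
Suppose that $(X_i,L_i)$ is an infinite sequence of such pairs, no two isomorphic over $\ol k$. We may assume that each $L_i$ is primitive. After one finite extension of $k$, we may also assume that $\Pic(X_i)=\Pic(\ol X_i)$ for all $i$. Put $M_i=\H^2_{\cris}(X_i/W)$. We pass to subsequences without further mention.

\smallskip
\emph{Step 1: lifts over a fixed field.}
If $\Pic(X_i)$ has rank one, then $L_i$ is ample and $\bar L_i\ne0$. Otherwise Proposition~\ref{P:two}(1) gives an ample $h_i$ with $\bar h_i\notin k\bar L_i$. In either case, Propositions~\ref{P:two} and~\ref{P:disk} give a projective lift of $(X_i,L_i)$ over $W(k')[\sqrt p]$, corresponding to a period $\omega_i$. Let $Y_i$ be its generic fiber. Rational curves on $Y_i$ specialize to sums of rational curves, so $L_i$ is positive on them. Hence $L_i$ is ample on $Y_i$.

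The degrees $L_i^{2n}$ are bounded, so the $(Y_i,L_i)$ lie in finitely many components of $\ms M$. Each comes from a point of one of finitely many charts, over an extension of bounded degree. A $p$-adic field has finitely many extensions of bounded degree. We may therefore assume that all the $(Y_i,L_i)$ come from points $u_i\in U(K)$, for a single chart $U\to\ms M^0$ and a single $p$-adic field $K\supset W(k')[\sqrt p]$.

The points $y_i=\rho(u_i)$ lie in the preimage of $\ms S(\ms O_K)$ in $Z(K)$. This set is compact, as $Z\to\ms S_K$ is finite. So we may assume that $y_i\to y$. Choose a closed polydisk $D\subset Z^{\mathrm{an}}$ centered at $y$ on which \eqref{E:triv} holds, and assume that it contains all the $y_i$. Let $w\colon D\to E$ be a generator of the line $F^1\mathbf E_{\dR}$. Proposition~\ref{P:KS}(3) at $u_i$ gives an isometry
\[
\theta_i\colon L_i^\perp\longrightarrow E,\qquad L_i^\perp\subset M_i\otimes K,
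\]
which takes the line spanned by $\omega_i$ to the line spanned by $w(y_i)$.

\smallskip
\emph{Step 2: comparison of norms.}
Give $M_i\otimes K$ the norm defined by $M_i$, and give $E$ the norm defined by $\End\H^1_{\cris}(A_x)$. We claim that $\theta_i$ and $\theta_i^{-1}$ are bounded independently of $i$.

Over $U$, consider the $p$-adic local systems $\H^2(1)$ of the universal family and $\End\H^1(A)$. Each contains $\rho^*\mathbf E_p$ as an orthogonal summand, where the second carries the trace form. Projecting to this summand gives maps between them in both directions. Since $U$ is connected, a single power $p^s$ makes both maps preserve the $\Z_p$-lattices. Restrict to $u_i$ and apply the functor $\DD$ of \S\ref{S:form}. We obtain integral maps in both directions between $M_i$, with scalars extended, and $\End\H^1_{\cris}(A_x)$. They induce $p^s\theta_i$ and $p^s\theta_i^{-1}$. This proves the claim.

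\smallskip
\emph{Step 3: families over a common disk.}
By Step 2, we can shrink $D$ once so that, for every $i$ with $y_i\in D$,
\[
\sup_{z\in D}\,\bigl\|\theta_i^{-1}w(z)-\theta_i^{-1}w(y_i)\bigr\|\le|p|\cdot\bigl\|\theta_i^{-1}w(y_i)\bigr\|.
\]
After scaling by a constant, $\theta_i^{-1}w$ then spans a period of $X_i$ over $\Lambda=\ms O(D)^\circ$, orthogonal to $L_i$. By Proposition~\ref{P:disk}, it comes from a smooth proper formal scheme $\mf X_i$ over $\Lambda$ with a line bundle. At every point of $D$, this family is a formal lift of $(X_i,L_i)$. At $y_i$ its generic fiber is $(Y_i,L_i)$.

Let $D_i^\circ\subset D$ be given by Lemma~\ref{L:open} at $y_i$. The embedded family over $D_i^\circ$ defines a map to the analytification of a Hilbert scheme \cite[\S4]{Co2}. By connectedness, its fibers are polarized hyperk\"ahler varieties belonging to $\ms M^0$. Composing with $\ms M^0\to Z'$ gives a map $D_i^\circ\to Z'^{\mathrm{an}}$. We claim that this is the restriction of the map $Z\to Z'$, and in particular does not depend on $i$.

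As $D_i^\circ$ is smooth and connected, it suffices to check this on the formal completion $\widehat D$ of $D$ at $y_i$. There our family is induced by a map $\tau\colon\widehat D\to U$ with $\tau(y_i)=u_i$. Trivialize its primitive de Rham cohomology horizontally using $\theta_i$. By Proposition~\ref{P:KS}(3), its period map is $[w]\circ\rho\circ\tau$. By construction, its period map is $[w]$. Since $[w]$ is \'etale, $\rho\circ\tau$ is the inclusion of $\widehat D$ in $Z$. The claim follows from Proposition~\ref{P:KS}(4).

\smallskip
\emph{Step 4: conclusion.}
Let $\delta$ bound the number of isomorphism classes in a geometric fiber of $\ms M^0\to Z'$. Choose $\delta+1$ indices $i$, and a point $z\in D(\ol K)$ lying in all the corresponding $D_i^\circ$. By Step 3, two of the formal schemes $\mf X_{i,z}$ have isomorphic polarized generic fibers over a finite extension of $K$. By Proposition~\ref{P:MM}, the corresponding pairs $(X_i,L_i)$ are isomorphic over $\ol k$. This is a contradiction.
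\end{proof}

\subsection{Proof of Main Theorem (1)}

A deformation type determines $n$, $b$ and $\Delta$, so it suffices to treat the class $\ms F$. By Proposition~\ref{P:low}, each $X\in\ms F$ has a rationally positive line bundle $L$ over $k$ with $q(L)\le d$. By Proposition~\ref{P:pairs}, the pairs $(X,L)$ lie in finitely many isomorphism classes over $\ol k$.

It remains to see that each pair has finitely many forms over $k$. The group $G=\Aut(\ol X,L)$ acts on $\Pic(\ol X)$ through a finite quotient, because $L^\perp$ is negative definite. The kernel fixes an ample class, so it is the group of points of a group scheme of finite type. This group scheme is finite, since $\H^0(X,T_X)=0$. Thus $G$ is finite, and so is the set $\H^1(k,G)$ that classifies the forms of $(X,L)$. \qed

\begin{remark}
The proof also shows that $X$ has finitely many polarizations of each degree up to $\Aut(X)$. It does not show that rationally positive line bundles are ample, and it gives no explicit bound for the number of varieties.
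\end{remark}

\begin{thebibliography}{EFGMS}

\bibitem[AV1]{AV1} E. Amerik and M. Verbitsky, \emph{Rational curves on hyperk\"ahler manifolds}, Int. Math. Res. Not. (2015).

\bibitem[AV2]{AV2} E. Amerik and M. Verbitsky, \emph{Collections of orbits of hyperplane type in homogeneous spaces, homogeneous dynamics, and hyperk\"ahler geometry}, Int. Math. Res. Not. (2020).

\bibitem[An]{An} Y. Andr\'e, \emph{On the Shafarevich and Tate conjectures for hyperk\"ahler varieties}, Math. Ann. 305 (1996).

\bibitem[Ar]{Ar} M. Artin, \emph{Algebraization of formal moduli II. Existence of modifications}, Ann. of Math. 91 (1970).

\bibitem[AMRT]{AMRT} A. Ash, D. Mumford, M. Rapoport and Y.-S. Tai, \emph{Smooth compactifications of locally symmetric varieties}, 2nd ed., Cambridge, 2010.

\bibitem[BO1]{BO1} P. Berthelot and A. Ogus, \emph{Notes on crystalline cohomology}, Princeton, 1978.

\bibitem[BO2]{BO2} P. Berthelot and A. Ogus, \emph{$F$-isocrystals and de Rham cohomology I}, Invent. Math. 72 (1983).

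\bibitem[BMS]{BMS} B. Bhatt, M. Morrow and P. Scholze, \emph{Integral $p$-adic Hodge theory}, Publ. Math. IH\'ES 128 (2018).

\bibitem[Bl]{Bl} D. Blasius, \emph{A $p$-adic property of Hodge classes on abelian varieties}, Proc. Sympos. Pure Math. 55, Part 2 (1994).

\bibitem[BHT]{BHT} F. Bogomolov, B. Hassett and Y. Tschinkel, \emph{Constructing rational curves on K3 surfaces}, Duke Math. J. 157 (2011).

\bibitem[Bou]{Bou} S. Boucksom, \emph{Le c\^one k\"ahl\'erien d'une vari\'et\'e hyperk\"ahl\'erienne}, C. R. Acad. Sci. Paris 333 (2001).

\bibitem[BT]{BT} L. Brantner and L. Taelman, \emph{Deformations and lifts of Calabi--Yau varieties in characteristic $p$}, arXiv:2407.09256.

\bibitem[dCM]{dCM} M. de Cataldo and L. Migliorini, \emph{The hard Lefschetz theorem and the topology of semismall maps}, Ann. Sci. \'ENS 35 (2002).

\bibitem[Ch1]{Ch1} F. Charles, \emph{The Tate conjecture for K3 surfaces over finite fields}, Invent. Math. 194 (2013).

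\bibitem[Ch2]{Ch2} F. Charles, \emph{Birational boundedness for holomorphic symplectic varieties, Zarhin's trick for K3 surfaces, and the Tate conjecture}, Ann. of Math. 184 (2016).

\bibitem[Co1]{Co1} B. Conrad, \emph{Irreducible components of rigid spaces}, Ann. Inst. Fourier 49 (1999).

\bibitem[Co2]{Co2} B. Conrad, \emph{Relative ampleness in rigid geometry}, Ann. Inst. Fourier 56 (2006).

\bibitem[D1]{D1} P. Deligne, \emph{La conjecture de Weil pour les surfaces K3}, Invent. Math. 15 (1972).

\bibitem[D2]{D2} P. Deligne, \emph{Rel\`evement des surfaces K3 en caract\'eristique nulle}, Lecture Notes in Math. 868 (1981).

\bibitem[EFGMS]{EFGMS} P. Engel, S. Filipazzi, F. Greer, M. Mauri and R. Svaldi, \emph{Boundedness of some fibered K-trivial varieties}, preprint, 2025.

\bibitem[EM]{EM} P. Engel and M. Mauri, \emph{Hyperk\"ahler SYZ conjecture}, arXiv:2610.12277.

\bibitem[FHL]{FHL} L. Fu, X. Huang and Z. Li, \emph{Supersingular Tate conjecture for irreducible symplectic varieties of known types: I}, arXiv:2609.38801.

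\bibitem[FLTZ]{FLTZ} L. Fu, Z. Li, T. Takamatsu and H. Zou, \emph{Unpolarized Shafarevich conjectures for hyper-K\"ahler varieties}, arXiv:2203.10391.

\bibitem[HYZ]{HYZ} P. Hamacher, Z. Yang and X. Zhao, \emph{On the Tate conjecture for divisors on varieties with $h^{2,0}=1$ in positive characteristics}, arXiv:2207.11904.

\bibitem[Hu1]{H1} D. Huybrechts, \emph{Finiteness results for compact hyperk\"ahler manifolds}, J. Reine Angew. Math. 558 (2003).

\bibitem[Hu2]{H2} D. Huybrechts, \emph{The K\"ahler cone of a compact hyperk\"ahler manifold}, Math. Ann. 326 (2003).

\bibitem[Ka]{Ka} N. Katz, \emph{Slope filtration of $F$-crystals}, Ast\'erisque 63 (1979).

\bibitem[KaMe]{KaMe} N. Katz and W. Messing, \emph{Some consequences of the Riemann hypothesis for varieties over finite fields}, Invent. Math. 23 (1974).

\bibitem[Ki]{Ki} M. Kisin, \emph{Integral models for Shimura varieties of abelian type}, J. Amer. Math. Soc. 23 (2010).

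\bibitem[Ko]{Ko} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[KM]{KM} J. Koll\'ar and T. Matsusaka, \emph{Riemann--Roch type inequalities}, Amer. J. Math. 105 (1983).

\bibitem[LMS]{LMS} M. Lieblich, D. Maulik and A. Snowden, \emph{Finiteness of K3 surfaces and the Tate conjecture}, Ann. Sci. \'ENS 47 (2014).

\bibitem[LZ]{LZ} R. Liu and X. Zhu, \emph{Rigidity and a Riemann--Hilbert correspondence for $p$-adic local systems}, Invent. Math. 207 (2017).

\bibitem[LL]{LL} E. Looijenga and V. Lunts, \emph{A Lie algebra attached to a projective variety}, Invent. Math. 129 (1997).

\bibitem[MP1]{MP1} K. Madapusi Pera, \emph{The Tate conjecture for K3 surfaces in odd characteristic}, Invent. Math. 201 (2015).

\bibitem[MP2]{MP2} K. Madapusi Pera, \emph{Integral canonical models for Spin Shimura varieties}, Compos. Math. 152 (2016).

\bibitem[MY]{MY} E. Markman and K. Yoshioka, \emph{A proof of the Kawamata--Morrison cone conjecture for holomorphic symplectic varieties of $K3^{[n]}$ or generalized Kummer deformation type}, Int. Math. Res. Not. (2015).

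\bibitem[MM]{MM} T. Matsusaka and D. Mumford, \emph{Two fundamental theorems on deformations of polarized varieties}, Amer. J. Math. 86 (1964).

\bibitem[Mau]{Mau} D. Maulik, \emph{Supersingular K3 surfaces for large primes}, Duke Math. J. 163 (2014).

\bibitem[NO]{NO} N. Nygaard and A. Ogus, \emph{Tate's conjecture for K3 surfaces of finite height}, Ann. of Math. 122 (1985).

\bibitem[Og]{Og} A. Ogus, \emph{Supersingular K3 crystals}, Ast\'erisque 64 (1979).

\bibitem[OA]{OA} OpenAI, \emph{The strong hyperk\"ahler SYZ conjecture}, preprint, 2026, github.com/openai/math.

\bibitem[Scho]{Scho} P. Scholze, \emph{$p$-adic Hodge theory for rigid-analytic varieties}, Forum Math. Pi 1 (2013).

\bibitem[Schw]{Schw} M. Schwald, \emph{On the definition of irreducible holomorphic symplectic manifolds and their singular analogs}, Int. Math. Res. Not. (2022).

\bibitem[Y]{Y} Z. Yang, \emph{On irreducible symplectic varieties of $K3^{[n]}$-type in positive characteristic}, arXiv:1911.05653.

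\bibitem[Za]{Za} Yu. Zarhin, \emph{Endomorphisms of abelian varieties and points of finite order in characteristic $p$}, Mat. Zametki 21 (1977).

\bibitem[Zou]{Zou} H. Zou, \emph{Rational multisections and unirationality of supersingular K3 surfaces}, arXiv:2611.26115.

\end{thebibliography}

\end{document}
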